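\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\uc}{\mathbb{S}^1}
\newcommand{\si}{\sigma}
\newcommand{\Ta}{\Theta}
\newcommand{\Ga}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\imp}{\mathrm{Imp}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{Wandering Polygons and Hausdorff Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quadratic and unicritical laminations have no \emph{wandering triangles},
and the models of their parameter spaces depend on this fact. We show that
in every degree $d\ge 3$ it fails on a set of maximal dimension. Polynomials
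whose Julia set is a dendrite with a wandering branch point form a set of
full Hausdorff dimension $2d-2$ near every point of the Shilov boundary of
the connectedness locus. The critical portraits with wandering polygons of
$n_1,\dots,n_k$ vertices form a null set of Hausdorff dimension exactly
$d-1-\sum(n_i-3)$, for all $n_1,\dots,n_k$ allowed by the Blokh--Levin
inequality.
\end{abstract}

\maketitle

\section*{Introduction}

Invariant laminations translate the topology of polynomial Julia sets into
the combinatorics of the map $\si_d(x)=dx$ on the circle. Thurston's model of
the Mandelbrot set \cite{thu85} rests on his theorem that every polygon of a
quadratic lamination is preperiodic or precritical. This remains true for
laminations of any degree with one critical set \cite{lev98}, and
Bhattacharya, Blokh and Schleicher \cite{bbs22} use it to carry the whole
model over to the unicritical case. Thurston regarded the possible existence
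of \emph{wandering} polygons, which are neither preperiodic nor precritical,
as a basic obstacle to a theory for general polynomials.

Kiwi \cite{kiw02} proved that a wandering polygon has at most $d$ vertices.
Blokh and Levin \cite{bl02} proved that wandering polygons with
$n_1,\dots,n_k$ vertices and disjoint orbits satisfy $\sum(n_i-2)\le d-2$,
and Childers \cite{chi07} showed that they force critical orbits to be
recurrent. Blokh and Oversteegen \cite{bo04} discovered cubic wandering
triangles; Buff, Canela and Roesch \cite{bcr} gave a second construction.
Blokh, Curry and Oversteegen showed that the cubic critical portraits with a
wandering triangle are dense and locally uncountable \cite{bco13}, but meager
\cite{bco12}.

This leaves open how large the obstacle is. The examples are limits of very
special critical relations, and could conceivably form a set of dimension
zero. We know of no positive lower bound for the dimension in the literature,
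even for $d=3$. Let $d\ge3$, and let $n_1,\dots,n_k\ge 3$ satisfy the
Blokh--Levin inequality. We prove the following:

\smallskip
\noindent (1) in every open set that meets the Shilov boundary of the
connectedness locus, the polynomials whose Julia set is a dendrite with a
wandering branch point have full Hausdorff dimension $2d-2$; those with
wandering branch points of valences $n_1,\dots,n_k$ have dimension at least
$2\bigl(d-1-\sum(n_i-3)\bigr)$ (Theorem~\ref{t:main});

\noindent (2) in the $(d-1)$-dimensional space of critical portraits, those
with wandering polygons of $n_1,\dots,n_k$ vertices have Hausdorff dimension
exactly
\[
d-1-\sum_{i=1}^k(n_i-3),
\]
so triangles cost nothing and each further vertex costs one dimension
(Theorem~\ref{t:dim});

\noindent (3) all these sets of critical portraits have Lebesgue measure zero
(Theorem~\ref{t:upper}).
\smallskip

Shishikura \cite{shi98} proved that the boundary of the Mandelbrot set has
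dimension two, and Gauthier \cite{gau12} proved that the support of the
bifurcation measure has full dimension locally. For polynomials this support
is the Shilov boundary \cite{df08}, and (1) says that its full dimension is
already carried by the maps for which Thurston's theorem fails. We do not
know whether the bound in (1) is exact when some $n_i>3$.

Several ideas are borrowed. Collapsing a side of a polygon along a critical
chord and later reopening it goes back to \cite{bo04}. Following critical
values in the holes of a polygon goes back to \cite{kiw02,chi07}, and
Lemma~\ref{l:forest} is close in spirit to the growing trees of \cite{bl02}.
The exponent $2q/(q+1)$ produced by a parabolic point with $q$ petals is
Shishikura's \cite{shi98}; see also \cite{mcm00}. Here it has to be attained
on a set of \emph{cutpoints}.

Section 1 collects definitions and known results. Section 2 contains the
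upper bound. In Section 3 we connect horseshoes of leaves to the critical
chords, and in Section 4 we use them to construct wandering polygons.
Section 5 produces horseshoes of planar dimension close to two. In Section 6
we pass to polynomials.

\section{Preliminaries}

Throughout, $d\ge3$, $\uc=\mathbb R/\mathbb Z$ and $\si=\si_d$. Arcs are
oriented counterclockwise; unless stated otherwise they are closed and
non-degenerate.

\subsection{Critical portraits and laminations}

A \emph{portrait} is a family $\Ta=\{\Ta_1,\dots,\Ta_{d-1}\}$ of two-point
subsets of $\uc$ that span pairwise disjoint chords and such that each
$\si(\Ta_j)$ is a point $v_j$, called a \emph{critical value}. These are the
generic critical portraits. The $v_j$ are local coordinates on the space of
portraits; measure and dimension refer to them.

Set $\Ta^+=\bigcup\Ta_j$. The chords cut $\uc\setminus\Ta^+$ into $d$
\emph{cells}, each a finite union of open arcs. On a cell, $\si$ is
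injective, preserves cyclic order, and omits only critical values. The
\emph{itinerary} of an angle lists the cells that its orbit visits. Here a
point of $\Ta^+$ is counted in the cell that follows it, which keeps $\si$
injective on cells. The portrait has \emph{aperiodic kneading} if no point of
$\Ta^+$ has periodic itinerary under this convention or the opposite one.

\begin{thm}[\cite{kiw04,kiw05}]\label{t:kiwi}
If $\Ta$ has aperiodic kneading, there is a unique $\si$-invariant
laminational equivalence relation $\sim_\Ta$ for which every $\Ta_j$ lies in
a class. Its classes are finite and have disjoint convex hulls,
$\uc/{\sim_\Ta}$ is a dendrite, and angles with equal itineraries are
equivalent.
\end{thm}

A class either contains some $\Ta_j$, and is then called \emph{critical}, or
lies in one cell.

\begin{defn}
Let $\nn=(n_1,\dots,n_k)$ with $k\ge1$ and $n_i\ge3$. Classes $G_1,\dots,G_k$
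form a \emph{wandering collection of type $\nn$} if $\#G_i=n_i$ and the
classes $G_i^t=\si^t(G_i)$, $1\le i\le k$, $t\ge0$, are pairwise distinct and
non-critical. Let $\W_d(\nn)$ be the set of portraits with aperiodic kneading
that have such a collection. Set $\kappa=\sum(n_i-3)$.
\end{defn}

\begin{thm}[{\cite[Theorem B]{bl02}}]\label{t:bl}
If $\Ta\in\W_d(\nn)$, then $\sum(n_i-2)$ is less than the number of critical
classes. In particular, $\sum(n_i-2)\le d-2$.
\end{thm}

Call $\nn$ \emph{admissible} if $\sum(n_i-2)\le d-2$, and \emph{maximal} if
equality holds. Appending threes makes an admissible type maximal and does
not change $\kappa$. For a maximal type, $d-1-\kappa=k+1$.

\subsection{Polynomials}

We consider monic centered polynomials of degree $d$. Let $\Xc_d$ be the
closure of the set of those whose critical points are all strictly
preperiodic. By \cite{df08}, $\Xc_d$ is the support of the bifurcation
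measure and the Shilov boundary of the connectedness locus. If $J_f$ is
connected and locally connected, $\gamma_f(x)$ denotes the landing point of
the ray of angle $x$.

Kiwi assigns to each portrait a non-empty compact subset $\imp(\Ta)$ of the
connectedness locus, its \emph{impression}. It consists of limits of maps in
the shift locus whose portraits tend to $\Ta$, and so depends upper
semicontinuously on $\Ta$.

\begin{thm}[\cite{kiw04,kiw05}]\label{t:imp}
If $\Ta$ has aperiodic kneading and $f\in\imp(\Ta)$, then all cycles of $f$
are repelling. There is a monotone semiconjugacy $\pi:J_f\to\uc/{\sim_\Ta}$
that sends the impression of each ray to the class of its angle, and
$\pi^{-1}(\pi(z))=\{z\}$ for periodic $z$.
\end{thm}

By \cite{kiw05}, a polynomial with strictly preperiodic critical points is
the entire impression of a possibly non-generic critical portrait. Generic
portraits are dense among all critical portraits. Hence:
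\begin{equation}\label{e:shilov}
\parbox{0.8\textwidth}{every open set meeting $\Xc_d$ contains $\imp(\Ta)$
for all $\Ta$ in some non-empty open set of portraits.}
\end{equation}

We use the following classical facts about a polynomial $F$ of degree $D$
with connected Julia set \cite{gm93,hub93,mil06}.

\noindent (P1) Periodic rays land at repelling or parabolic periodic points.
Each such point receives finitely many rays, at least one, all of the same
period.

\noindent (P2) A ray that lands at a repelling periodic point, or at a
non-precritical iterated preimage of one, moves continuously together with
its landing point when $F$ is perturbed.

\noindent (P3) (Yoccoz inequality.) If a repelling fixed point has
combinatorial rotation number $1/n$, a logarithm of its multiplier lies in
the closed disk of radius $(\log D)/n$ that touches the imaginary axis from
the right at $2\pi i/n$.

\noindent (P4) Each component of the complement of the closed fixed rays
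contains at most one fixed point.

\noindent (P5) If all fixed points are simple, their multipliers $\mu$
satisfy $\sum 1/(1-\mu)=0$.

Call $\Ta$ \emph{transitive} if each $v_j$ has a dense orbit in $\uc$. The
first part of the next lemma is close to results of \cite{bco12}.

\begin{lem}\label{l:real}
Let $\Ta$ be transitive and $f\in\imp(\Ta)$. Then $\Ta$ has aperiodic
kneading, $J_f$ is a dendrite, and the fibers of $\gamma_f$ are the
$\sim_\Ta$-classes. If $f_n\to f$ and the sets $J_{f_n}$ are connected and
locally connected, then $\gamma_{f_n}\to\gamma_f$ uniformly.
\end{lem}

\begin{proof}
Every finite word occurs in the itinerary of a dense orbit, so the kneading
is aperiodic. A class containing no $v_j$ has $d$ preimage classes. The
$f$-preimage of its $\pi$-fiber therefore has $d$ components, and this fiber
contains no critical value of $f$. Hence the closure of each critical orbit
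of $f$ projects onto $\uc/{\sim_\Ta}$. It then contains all periodic points,
so it equals $J_f$.

Thus $f$ is not renormalizable. By \cite[Theorem 1.1]{kvs09}, a
non-renormalizable polynomial with connected Julia set and only repelling
cycles has locally connected Julia set, each point of which lies in
arbitrarily small puzzle pieces. The fibers of $\pi$ are now finite and
connected, so $\pi$ is a homeomorphism.

Suppose that $x_n\to x$ and $\gamma_{f_n}(x_n)\to z\ne\gamma_f(x)$ along a
subsequence. Then $z$ has bounded orbit, so $z\in J_f$. The arc of $J_f$ from
$z$ to $\gamma_f(x)$ has a vertex of a puzzle piece in its interior. This
vertex is preperiodic and not precritical, and two of its rays separate $z$
from $\gamma_f(x)$. By (P2) these rays persist for $f_n$, and for large $n$
they separate the ray of angle $x_n$ from a fixed neighborhood of $z$. This
is a contradiction.
\end{proof}

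Call $\Ta$ \emph{typical} if it is transitive and is a continuity point of
$\imp$. Transitive portraits are residual, and so are the continuity points
of an upper semicontinuous compact-valued map \cite{for51}. Hence typical
portraits are dense.

\subsection{Cubes, passages and horseshoes}

Let the critical values of a portrait range independently over short arcs
$V_j$. Then $\Ta_j$ sweeps out two disjoint arcs $A_j,A_j'$. Set
$Z_j=A_j\cup A_j'$ and $Z=\bigcup Z_j$. If the $Z_j$ have disjoint convex
hulls, we call the resulting set $U$ of portraits a \emph{cube}. We name the
cells consistently over $U$.

A set is \emph{free} if, for every $j$, it lies in one component of
$\uc\setminus Z_j$. It then lies in one cell, the same for all portraits in
$U$. A \emph{pullback of order $r$} of an arc $Y$ is an arc $X$ that $\si^r$
maps homeomorphically onto $Y$. It is \emph{clean} if $\si^t(X)$ misses $Z$
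for $0\le t<r$.

\begin{defn}
Let $(Q,Q')$ and $(Y,Y')$ be pairs of disjoint arcs. A \emph{passage of
length $r$ from $(Q,Q')$ to $(Y,Y')$} is a pair of pullbacks $X\subset Q$ of
$Y$ and $X'\subset Q'$ of $Y'$, both of order $r$, such that
$\si^t(X\cup X')$ is free for $0\le t<r$. A \emph{loop} is a passage from a
pair to itself. A \emph{horseshoe} at $(Q,Q')$ consists of $K\ge2$ loops of a
common length $p\ge1$, with pairwise disjoint first arcs and pairwise
disjoint second arcs.
\end{defn}

Passages can be concatenated, and all these notions persist when the cube
shrinks. Distinct loops of a horseshoe have distinct itineraries, because
$\si$ is injective on cells.

\section{Wandering polygons: the upper bound}

Let $G_1,\dots,G_k$ be a wandering collection for $\Ta\in\W_d(\nn)$. A
\emph{hole} of $G_i^t$ is a component $(x,y)$ of its complement in $\uc$. Its
\emph{successor} $(\si(x),\si(y))$ is a hole of $G_i^{t+1}$, and this
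correspondence is bijective. A hole is \emph{short} if its length is less
than $1/d$, and \emph{long} otherwise.

\begin{lem}\label{l:holes}
A short hole lies in the same cell as its polygon and maps homeomorphically
onto its successor. The successor of a long hole contains a critical value.
The length of the third longest hole of $G_i^t$ tends to zero as
$t\to\infty$.
\end{lem}

\begin{proof}
A hole that meets $\Ta_j$ contains $\Ta_j$, and so is long. This gives the
first claim. If the successor of $(x,y)$ contains no critical value, its lift
$(x,y_1)$ starting at $x$ lies in the cell of $x$. The points just before $y$
lie in that cell too. Injectivity gives $y_1=y$, so $(x,y)$ is short.
Finally, the convex hulls of the $G_i^t$ are disjoint, so their areas tend to
zero.
\end{proof}

Short holes grow, so every hole eventually becomes long. We give \emph{tags}
to holes as follows. The successor of a long hole gets a tag $(j,0)$, where
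$v_j$ is a critical value in it. The successor of a short hole with tag
$(j,s)$ gets the tag $(j,s+1)$. For large $t$, every hole of $G_i^t$ has a
tag $(j,s)$, with $s<t$, and contains $\si^s(v_j)$.

\begin{lem}\label{l:forest}
For each of finitely many polygons $G_i^t$, select some tagged short holes
and join their tags by a simple path. The resulting graph on the set of tags
has no cycles and no multiple edges.
\end{lem}

\begin{proof}
Suppose that there is a cycle, possibly of length two. Among the polygons
that contribute edges to it, choose $G$ with the shortest longest hole. Let
$G'$ be another such polygon. Then $G$ does not lie in a short hole of $G'$,
since otherwise a hole of $G$ would contain the complement of that short hole
and be longer than all holes of $G'$. Hence all short holes of $G'$ lie in
the hole of $G$ that contains $G'$.

Send each vertex $(j,s)$ of the cycle to the hole of $G$ containing
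$\si^s(v_j)$. This collapses every edge that does not come from $G$. We get a
non-trivial closed walk without repeated edges in the simple path of $G$,
which is impossible.
\end{proof}

\begin{lem}\label{l:count}
Let $L\ge1$. Every portrait with aperiodic kneading is interior to a cube $U$
with the following property. For every word $w$ of length $N$, the angles
whose itinerary begins with $w$ for at least one portrait in $U$ are covered
by $O(d^{2dN/L})$ arcs of length $d^{-N}$, uniformly in $w$.
\end{lem}

\begin{proof}
No point of $\Ta^+$ is periodic. So we can choose $U$ and $r$ such that any
orbit comes within $d^{-r}$ of a given component of $Z$ at most once in $L$
consecutive steps.

Let $x$ have itinerary $w_0w_1\dots$, and let $E_t$ be the half-open $d$-adic
interval of length $d^{t-N-r}$ containing $\si^t(x)$. There are $d^r$ choices
for $E_N$. Given $E_{t+1}$, the candidates for $E_t$ are those of its $d$
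preimage intervals that meet the cell $w_t$ for some portrait in $U$. A
candidate that misses $Z$ lies in this cell for all portraits in $U$, so by
injectivity it is the only candidate. Thus a choice arises only at times when
$E_t$ meets $Z$. Any sequence of choices has at most $2d(N/L+1)$ such times.
\end{proof}

\begin{thm}\label{t:upper}
The set $\W_d(\nn)$ has Hausdorff dimension at most $d-1-\kappa$, and
Lebesgue measure zero.
\end{thm}

\begin{proof}
Fix $L$, and call a hole \emph{tiny} if it is shorter than $d^{-L}$. Fix a
cube from Lemma~\ref{l:count} and a time $t_0$. Consider the portraits of
$\W_d(\nn)$ in this cube for which, at all times $t\ge t_0$, every hole is
tagged and $G_i^t$ has at least $n_i-2$ tiny holes. Countably many such sets
cover $\W_d(\nn)$.

Let $N-t_0$ be a multiple of $L$, and cut $[t_0,N)$ into blocks of length
$L$. At the start of each block select all tiny holes, and follow their
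successors through the block. These remain short. At each time, join the tags
of the selected holes of each polygon by a path, in the order given by a
fixed numbering of the holes of $G_i$. By Lemma~\ref{l:forest} we get a
forest on the $(d-1)N$ tags $(j,s)$ with $s<N$. It has at least
$\kappa(N-t_0)$ edges.

After $L$ steps a tag $(j,s)$ becomes either $(j,s+L)$ or some $(j',s')$ with
$s'<L$. Hence there are only $O\bigl((2dL)^{nN/L}\bigr)$ possible forests,
where $n=\sum n_i$. By Lemma~\ref{l:holes}, adjacent tags mark points in the
same cell. So a given forest allows at most $d^{(d-1)N-\kappa(N-t_0)}$
possibilities for the first $N$ symbols of the itineraries of
$v_1,\dots,v_{d-1}$. By Lemma~\ref{l:count}, our set has dimension at most
\[
d-1-\kappa+\frac{n\log_d(2dL)+2d^2}{L}.
\]
Letting $L\to\infty$ proves the first claim.

For the second claim we may assume that all $v_j$ have equidistributed
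orbits. By Lemma~\ref{l:real}, $\sim_\Ta$ is then the landing relation of a
Julia set with a branch point. For a connected Julia set other than an
interval, the angles of biaccessible points form a null set \cite{ms13}. So
the compact set $E$ of angles that are equivalent to an angle at distance at
least $d^{-L}$ is null.

Call $t\ge t_0$ \emph{exceptional} if $G_1^t$ has two holes that are not
tiny. Then $G_1^t\subset E$, so the tag of the shortest hole marks a point at
distance $o(1)$ from $E$. These tags are distinct for distinct exceptional
times. Indeed, if tiny holes of two of our polygons intersect, then one
polygon lies in a tiny hole of the other, and has just one hole that is not
tiny. By equidistribution, there are only $o(N)$ exceptional times below $N$.

Therefore the forest has at least $(\kappa+\frac12)N$ edges for all large
$N$. The same count shows that these portraits form a set of dimension at
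most $d-\frac32$, which is null.
\end{proof}

\section{Basic properties of horseshoes}

Let $Y,Y'$ be disjoint arcs. An \emph{ear} of $(Y,Y')$ is a clean pullback of
one of the two arcs that begin with one of $Y,Y'$ and end with the other. An
ear consists of an \emph{initial end}, an open \emph{middle} and a
\emph{terminal end}, where the ends correspond to $Y$ and $Y'$. In the
appropriate order, the ends form a passage to $(Y,Y')$. A clean pullback of
an ear is again an ear.

\begin{lem}\label{l:ears}
Every cube $U$ contains a cube $U_1$ for which there is an arc $O$, centered
at $0$ and disjoint from $Z$, such that over $U_1$:
\begin{enumerate}
\item each $V_j$ contains a clean pullback of $O$;
\item for each $j$, the arc $O$ contains an ear $\Ga_j$ of $(A_j,A_j')$ whose
middle contains a clean pullback of $O$.
\end{enumerate}
Given a horseshoe at $(Q,Q')$ over $U$, we can also arrange that:
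\begin{enumerate}\setcounter{enumi}{2}
\item $O$ contains an ear $\Ga_0$ of some concatenation of loops, whose
middle contains a clean pullback of $O$;
\item there is a passage from $(Q,Q')$ to $(A_j,A_j')$ or $(A_j',A_j)$ for
some $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\Ta$ interior to $U$ and $m\ge2$ such that every $v_j$ first reaches
$0$ after exactly $m$ steps. The union $P$ of the orbits of the $v_j$ is
finite and misses $\Ta^+$. For now, use $\Ta^+$ in place of $Z$ in the
definition of ``clean''. If an arc misses $P$, then all its pullbacks are
clean, and every arc contains some of them.

Choose $w\notin P$ that also first reaches $0$ after $m$ steps. Take $O$ so
short that it misses $\Ta^+$, that its pullbacks of order $m$ around
$w,v_1,\dots,v_{d-1}$ are clean, and that the one around $w$ misses $P$. Then
every arc contains a clean pullback of $O$.

Let $\ell$ be a two-point set disjoint from $P$. We claim that the interior
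of $O$ contains a clean pullback of an arc with endpoints $\ell$. Itineraries
of length $n$ split $\si^{-n}(\ell)$ into $d^n$ pairs. Their chords do not
cross, because distinct cells are unlinked and $\si$ preserves cyclic order
on cells. So one pair consists of neighbors in $\si^{-n}(\ell)$. It bounds a
pullback $E_n$ of an arc with endpoints $\ell$. For $t<n$, the arc
$\si^t(E_n)$ is shorter than $1/d$ and has endpoints in one cell, so $E_n$ is
clean. If some $E_n$ misses $P$, pull it back into the interior of $O$.
Otherwise $0\in\si^m(E_n)$ for all $n$, and $\si^m(E_n)$ serves for large
$n$. This proves the claim.

Apply the claim to each $\Ta_j$. If a horseshoe is given, apply it also to a
pair of points outside $P$ determined by an infinite sequence of loops. In
the interior of each arc so obtained, fix a clean pullback of $O$.

For (4), pull a point of $Q\times Q'$ back along two different loops, getting
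pairs $\ell_1,\ell_2$. At the first time when their itineraries differ, their
images are separated by some $\Ta_j$. Pull $\Ta_j$ back along the common part
of the itineraries. The result separates $\ell_1$ from $\ell_2$, so it has
one point interior to $Q$ and one interior to $Q'$.

We have imposed finitely many open conditions. They persist if we thicken
$\Ta$ to a small cube $U_1$ centered at $\Ta$, and replace the infinite
sequence of loops by a long initial segment. This gives (2)--(4). For (1),
take the pullback of $O$ of order $m+s$ around $v_j$, with $s$ large.
\end{proof}

\begin{defn}
A \emph{frame} over a cube consists of:
\begin{itemize}
\item an arc $O$ centered at $0$ and disjoint from $Z$;
\item an ear $\Ga\subset O$ with initial end $I'$ and terminal end
$I\not\ni0$;
\item for each $j$, a clean pullback of $\Ga$ in $V_j$, and a passage
$\Psi_j$ from $(I,I')$ to $(A_j,A_j')$.
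\end{itemize}
\end{defn}

\begin{lem}\label{l:frame}
Given a horseshoe at $(Q,Q')$ over $U$, there is a cube $U_0\subset U$ that
carries a frame, together with passages from $(I,I')$ to $(Q,Q')$ and back.
\end{lem}

\begin{proof}
Take $U_1$, with its arcs $V_j,A_j,A_j'$, from Lemma~\ref{l:ears}. Inside
$V_l$ take a clean pullback of $O$, and in it the corresponding copy of
$\Ga_0$. In the middle of this copy take a clean pullback of $O$, and in it
the copy of $\Ga_1$. Continue in this way up to $\Ga_{d-1}$. We end with a
clean pullback $V_l^0$ of $O$ that lies in the middle of a copy of every
$\Ga_j$. The arcs $V_l^0$ define $U_0$.

Let $Y,Y'\subset V_l$ lie on opposite sides of $V_l^0$. Then the preimage of
$Y$ in $A_l$ and the preimage of $Y'$ in $A_l'$ form a free set over $U_0$.
So over $U_0$ there are passages from $(A_l,A_l')$, in either order, to the
ends of every $\Ga_j$, in either order. Put $\Ga=\Ga_1$. Its ends eventually
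map into $Z_1$, so they miss $0$. Concatenating these passages with those
given by the ears and by Lemma~\ref{l:ears}(4), and restricting to subarcs,
gives all the required passages.
\end{proof}

Suppose that the given horseshoe has $K$ loops of length $p$, and let
$s\ge1$, $s_0\ge0$. Pass from $(I,I')$ to $(Q,Q')$, follow $s$ arbitrary
loops and then $s_0$ fixed ones, and return. This gives a \emph{derived
horseshoe} at $(I,I')$. It has $K^s$ loops of length $p(s+s_0)+O(1)$.

\section{Constructing wandering polygons}

Fix a maximal type $\nn$, a frame over a cube $U_0$ with arcs
$V_j^0,A_j^0,A_j'^0$, and a horseshoe at $(I,I')$ with $K$ loops of length
$p$. We work over a shrinking cube $U\subset U_0$. Let $H_j$ be the component
of $\uc\setminus Z_j$ that runs from $A_j'$ to $A_j$.

The next definition describes a polygon with thickened vertices, some of
whose sides collapse along critical chords until only a leaf remains.

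\begin{defn}
A \emph{chain} consists of disjoint arcs $X_1,\dots,X_{m+2}$, a time $\tau$,
and $m\ge1$ \emph{pins} $(t_s,j_s)$, with $0\le t_1<\dots<t_m<\tau$ and
distinct \emph{labels} $j_s$, such that:
\begin{enumerate}
\item[(C1)] $X_1,\dots,X_{m+1}$ are pullbacks of $I$ and $X_{m+2}$ is a
pullback of $I'$, all of order $\tau$;
\item[(C2)] $\si^{t_s}$ maps $X_1,\dots,X_s$ onto $A_{j_s}$, maps $X_{s+1}$
onto $A'_{j_s}$, and maps the remaining arcs into $H_{j_s}$;
\item[(C3)] if $t<\tau$ and $(t,j)$ is not a pin, then
$\si^t(X_1\cup\dots\cup X_{m+2})$ lies in one component of
$\uc\setminus Z_j$.
\end{enumerate}
Thus $V_{j_s}=\si^{t_s+1}(X_1)$ is a pullback of $I$. Its order
$\tau-t_s-1$ is the \emph{depth} of the label $j_s$.
\end{defn}

Whenever we shrink the arcs of a chain, we shrink the $V_{j_s}$ so that
$V_{j_s}=\si^{t_s+1}(X_1)$ still holds. Chains with other labels remain
chains, since (C3) persists.

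A clean pullback $\Sigma\subset V_j$ of $\Ga$ gives a chain with the single
pin $(0,j)$. Namely, replace $V_j$ by the terminal end of $\Sigma$, and take
the arcs $A_j$, $A_j'$ and the preimage in $A_j^0$ of the initial end of
$\Sigma$. We call this chain, and its extensions as defined next, a
\emph{spare with base $\Sigma$}.

\subsection{Three operations}

\emph{Extension.} Choose a loop, and replace each $X_s$ by the subarc that
$\si^\tau$ maps onto an arc of this loop. This gives a chain with the same
pins, in which $\tau$ and all depths have grown by $p$.

\emph{Merging.} Take a chain as above, and a spare with arcs $Y_1=A_j$,
$Y_2=A_j'$, $Y_3$ whose label $j$ is not among the $j_s$. Note that $Y_3$
precedes $Y_1$ in $A_j^0$. Let $t_*$ be $\tau$ plus the length of $\Psi_j$.
Pull the spare back along $\Psi_j$ and then along the chain. We get pullbacks
of order $t_*$:
\begin{gather*}
\hat X_s\subset X_s\ \text{ of }Y_1\quad(1\le s\le m+1),\\
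\hat X_{m+2}\subset X_{m+2}\ \text{ of }Y_2,\qquad
\hat X_{m+3}\subset X_1\ \text{ of }Y_3.
\end{gather*}

These arcs form a chain with the old pins and the new pin $(t_*,j)$. Indeed,
for $t\ge\tau$ the conditions come from $\Psi_j$ and from the spare. For
$t<\tau$, only (C2) for $\hat X_{m+3}$ needs checking. This arc precedes
$\hat X_1$ in $X_1$. So at time $t_s$ it precedes the new $A_{j_s}$ inside
the old one, and therefore lies in the new $H_{j_s}$. Observe that (C3) holds
even for the cube as it was before merging.

\emph{Exchange.} In the same situation, let the base $\Sigma$ have order $r$
as a pullback of $\Ga$. Let $E$ be a clean pullback of $\Ga$, of order
$\ell$, contained in the middle of $\Ga$. Merge, but leave $V_{j_1}$
unchanged for the moment. Between $\hat X_{m+3}$ and $\hat X_1$ there is a
pullback $E'\subset X_1$ of $E$, of order $t_*+1+r$, that passes through
$\Sigma$. Set $\Sigma'=\si^{t_1+1}(E')\subset V_{j_1}$.

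We check that $\Sigma'$ is a clean pullback of $\Ga$. For $t_1<t\le t_*$, the
arc $\si^t(E')$ misses $Z_l$ whenever $(t,l)$ is not a pin, by (C3) and the
definition of $\Psi_j$. If $(t,l)$ is a pin, then $\si^t(E')$ precedes $A_l$
in $A_l^0$, and again misses $Z_l$. After time $t_*$ it follows the clean
arcs $\Sigma$ and $E$.

Now create a spare with base $\Sigma'$ and label $j_1$, and delete $\hat X_1$
and the pin $(t_1,j_1)$ from the merged chain. At time $t_1$, the image of
$\hat X_{m+3}$ precedes the new $A_{j_1}$ inside the old one, and the image
of $\hat X_2$ follows the new $A'_{j_1}$ inside the old one. Both lie in the
new $H_{j_1}$, as do the images of the other remaining arcs. So (C3) now
holds at $(t_1,j_1)$, and $\hat X_2,\dots,\hat X_{m+3}$ form a chain with $m$
pins.

After an exchange, each old arc of the chain contains exactly one new arc.
The cube has shrunk, no depth has decreased, and the depth of $j$ is
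unchanged. The label of the new spare has depth at most $t_*+r+\ell$.

\subsection{The construction}

The frame provides $d-1$ spares. By merging, form $k$ chains, the $i$-th with
$n_i-2$ pins and $n_i$ arcs. Since $\nn$ is maximal, exactly one spare is
left. In a \emph{round} we extend each of these $k+1$ chains by a loop. Let
$\Omega$ be the space of all sequences of such choices, with the uniform
product measure. After rounds $N_1<N_2<\dots$ we make exchanges between the
spare and the other $k$ chains, taken cyclically. All times, labels and
depths will be independent of $\omega\in\Omega$.

Set $N_0=0$, and suppose that $\nu-1$ exchanges have been made. Until the
next one, the numbers $\tau-pN$ after round $N$ stay constant for all chains,
and so does the order $r$ of the base of the spare. Let $D_\nu\ge1$ bound all
of them in absolute value.

Choose a point $w$ in the middle of $\Ga$ whose orbit is $1/\nu$-dense and
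reaches $0$, say after $L$ steps. After $L$ more rounds all depths are at
least $L$. The orbit of $w$ then misses $Z$, because $0\notin I$. Only
finitely many cubes can occur at this moment. So a pullback of $O$ around
$w$, of a large order $\ell_\nu\ge L$, is clean for all of them, lies in the
middle of $\Ga$, and consists of points with $2/\nu$-dense orbits. It
contains a pullback $E_\nu$ of $\Ga$ of the same order. Set
\[
N_\nu=N_{\nu-1}+\nu(D_\nu+\ell_\nu),
\]
and use $E=E_\nu$ in the $\nu$-th exchange.

The cubes shrink to a portrait $\Ta_\omega\in U_0$, with critical values
$v_j(\omega)$.

\begin{lem}\label{l:wander}
Every $\Ta_\omega$ is transitive. For almost every $\omega$, the portrait
$\Ta_\omega$ belongs to $\W_d(\nn)$ and has $d-1$ critical classes.
\end{lem}

\begin{proof}
An exchange always removes the earliest pin. Hence every label returns to the
spare infinitely often, and each $v_j$ visits infinitely many $E_\nu$. So
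$\Ta_\omega$ is transitive.

The arcs of the $i$-th chain shrink to a set $T_i$ of $n_i$ points. The first
pin time of this chain tends to infinity, so by (C3) every image of $T_i$
lies in one cell. Thus all these images have $n_i$ points, and $T_i$ lies in
a class $G_i$. At an exchange, all arcs of the chain pass through the base of
the old spare. So the points of $T_i$ have dense orbits. Consequently $G_i$
is not preperiodic, and only finitely many of its images are critical.

Fix $i\ne l$ and $u\in\mathbb Z$. If $G_i^t=G_l^{t+u}$ for some $t$, then the
itineraries of $T_i$ and $T_l$ eventually agree after a shift by $u$.
Consider the loop chosen for the $i$-th chain halfway between rounds
$N_{\nu-1}$ and $N_\nu$. For large $\nu$, the corresponding $p$ symbols of
the itinerary of $T_l$ are determined by the choices for the $l$-th chain
between these rounds. Distinct loops have distinct itineraries, so the
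symbols agree with probability at most $1/K$, independently for different
$\nu$. Hence almost surely the $G_i$ have disjoint orbits.

Late images of the $G_i$ then form a wandering collection whose $i$-th member
has at least $n_i$ points. Since $\nn$ is maximal, Theorem~\ref{t:bl} shows
that it has exactly $n_i$ points and that there are $d-1$ critical classes.
\end{proof}

\begin{lem}\label{l:sep}
Suppose that $\omega$ and $\omega'$ first differ in round $N+1$. There are a
label $j$ and a number $\rho=pN+o(N)$, with a uniform error term, such that:
\begin{enumerate}
\item $v_j(\omega)$ and $v_j(\omega')$ lie in one pullback of $I$ of order
$\rho$, and $\si^\rho$ sends them into the first arcs of different loops;
\item $[0,\rho)$ contains $N$ disjoint time intervals of length $p$, at the
start of each of which the orbit of $v_j(\omega)$ is in the first arc of a
loop.
\end{enumerate}
\end{lem}

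\begin{proof}
Let $j$ be the label of the \emph{last} pin of a chain for which the choices
differ, and let $\rho$ be its depth just before round $N+1$. Then (1) is
clear. Each earlier round contributes an interval as in (2). These intervals
are disjoint because depths never decrease. In particular, $\rho\ge pN$.

Let $N_\nu\le N<N_{\nu+1}$. Just before the $\nu$-th exchange all depths are
at most $pN_\nu+D_\nu$. Just after it, the last label of each of the $k$
chains still obeys this bound, and the label of the new spare has depth at
most $pN_\nu+2D_\nu+\ell_\nu+O(1)$. Hence $\rho\le pN+2N/\nu+O(1)$.
\end{proof}

We use the mass distribution principle in the following form. Let $\Phi$ map
a set $\Omega'\subset\Omega$ of positive outer measure to a metric space, and
let $c>0$, $R>1$. Suppose that $\Phi(\omega)$ and $\Phi(\omega')$ are at
least $cR^{-N}$ apart whenever $\omega,\omega'$ first differ in round $N+1$.
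Then the preimage of a set of diameter less than $cR^{-N}$ has outer measure
at most $K^{-(k+1)N}$. Therefore
\begin{equation}\label{e:mass}
\dim_H\Phi(\Omega')\ge(k+1)\frac{\log K}{\log R}.
\end{equation}

\begin{thm}\label{t:dim}
For every admissible type $\nn$,
\[
\dim_H\W_d(\nn)=d-1-\sum_{i=1}^k(n_i-3).
\]
\end{thm}

\begin{proof}
By Theorem~\ref{t:upper}, it suffices to prove that
$\dim_H\W_d(\nn)\ge k+1$ for maximal $\nn$.

Consider the Chebyshev portrait $\Ta_j=\{\pm j/(2d)\}$. Its cells are
symmetric under $x\mapsto-x$, and the orbits of its critical values lie in
$\{0,\frac12\}$. Let $Q=[\frac19,\frac18]$. It contains $K\ge d^p/72-2$
pullbacks $X$ of itself of order $p$. Over a small cube around this portrait,
the pairs $(X,-X)$ form a horseshoe at $(Q,-Q)$.

Apply Lemma~\ref{l:frame}, and run the construction with a derived horseshoe
that has $K^s$ loops of length $p'=ps+O(1)$. By Lemmas~\ref{l:wander} and
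\ref{l:sep}(1), inequality \eqref{e:mass} applies to
$\omega\mapsto\Ta_\omega$ with any $R>d^{p'}$. Hence
\[
\dim_H\W_d(\nn)\ge(k+1)\frac{s\log K}{p'\log d}.
\]
Let $s\to\infty$ and then $p\to\infty$.
\end{proof}

\section{Horseshoes near parabolic polynomials}

For a horseshoe at $(Q,Q')$ with loops of length $p$, let $\Lambda\subset Q$
be the Cantor set of angles whose $\si^p$-orbit stays in the first arcs of
the loops.

\begin{lem}\label{l:two}
Let $U$ be a cube and $0<\delta<2$. There are a typical portrait $\Ta\in U$,
a polynomial $f\in\imp(\Ta)$, a number $M>1$, and a horseshoe with $K$ loops
of length $p$ over a cube centered at $\Ta$, such that
\[
|(f^p)'|<M\ \text{ on }\gamma_f(\Lambda),\qquad K\ge M^\delta.
\]
\end{lem}

\begin{proof}
Fix $q\ge2$ with $2q/(q+1)>\delta$. We construct a periodic point with two
cycles of branches. A critical point in one cycle of branches makes the
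periodic point almost parabolic, while the other cycle carries a horseshoe.

\emph{Step 1: the combinatorics.} Pass to the cube $U_1$ of
Lemma~\ref{l:ears}. For $i=1,2$, the arc $V_i$ contains an ear $B_i$ of
$(A_{3-i},A'_{3-i})$, say of order $m_i-1$. Set $m=m_1+m_2$ and $D=d^{qm}$.
Each $x\in B_{3-i}$ has a $\si^{m_i}$-preimage $\mathsf0x$ in the initial end
of $B_i$, and a preimage $\mathsf1x$ in the terminal end. The following rule
holds for $x,y\in B_{3-i}\setminus\{v_{3-i}\}$.

\smallskip
\noindent $(*)$ Preimages of $x$ and $y$ have the same itinerary until they
reach $x$ and $y$, provided that either they have equal prefixes and $x,y$
are on the same side of the critical value, or they have different prefixes
and $x,y$ are on opposite sides.
\smallskip

In each $B_i$, let $R_i=\{r_0<\dots<r_{2q-1}\}$ consist of the points whose
addresses are the shifts of $(\mathsf0^{2q-1}\mathsf1)^\infty$. Suppressing
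$i$, we have $r_l=\mathsf0r_{l+1}$ for $l<2q-1$, and
$r_{2q-1}=\mathsf1r_0$. Assume that $r_0<v_i<r_1$ for $i=1,2$. By $(*)$, the
points of $R_i$ have a common itinerary. The map $\si^m$ permutes them in two
cycles, with rotation number $1/q$.

Put $a=\mathsf0^{2q-2}\mathsf{01}$ and $b=\mathsf0^{2q-2}\mathsf{10}$.
Identify $[r_0,r_1]\subset B_i$ affinely with $[0,1]$. Prefixing these words
gives inverse branches of $\si^{qm}$:
\[
ax=x/D,\qquad bx=1-(1-x)/D.
\]
Rule $(*)$ also holds on $[r_0,r_1]$ for the prefixes $a,b$ and the critical
value $v_i$. To see this, prefix the letters one at a time. The last letters
of $a$ and $b$ differ, so the first step gives the stated condition. The
second step is always allowed, because $\mathsf1x\ge r_1$ and
$\mathsf0x\le r_0$. All later steps prefix $\mathsf0$ to points that are at
least $r_1$.

For $n\ge3$, let $y_0<\dots<y_{n-1}$ be the points of $B_1$ whose addresses
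are the shifts of $(a^{n-1}b)^\infty$. Choose typical portraits
$\Ta^{(n)}\in U_1$ with
\[
y_0<v_1<y_1,\qquad \tfrac13<v_2<\tfrac23,
\]
and choose $f_n\in\imp(\Ta^{(n)})$. Passing to a subsequence, we have
$f_n\to f_\infty$. Write $F_n=f_n^{qm}$ and $\gamma_n=\gamma_{f_n}$. The rays
of $R_2$ land at a fixed point $\alpha_n$ of $f_n^m$. By $(*)$, the rays of
$y_0,\dots,y_{n-1}$ land at a fixed point $\beta_n$ of $F_n$, with rotation
number $1/n$. We may assume that $\alpha_n\to\alpha_\infty$ and
$\beta_n\to\beta_\infty$.

Each $R_i$ is an entire class. Indeed, let $(x,y)=(y_0,y_1)$ if $i=1$, and
$(x,y)=(1/D,1-1/D)$ if $i=2$. Then $a^lx$ and $b^ly$ are equivalent, and
converge to $r_0$ and $r_1$ from inside. Since classes are finite and
unlinked, the class of $R_i$ misses the open arc $(r_0,r_1)$. Every hole of
$R_1$ or $R_2$ has one of these two holes among its successors, which proves
the assertion.

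\emph{Step 2: a strip with bounded geometry.} Work in $B_2$, and set
$Y=[0,1/D]$, $Y'=[1-1/D,1]$. Let $S_n$ be the open strip between the pair of
rays $\{0,1\}$ and the pair of rays $\{1/D,1-1/D\}$ of $f_n$. By $(*)$, the
set $aY\cup bY'$ stays in single cells for $qm$ steps. Also, $f_n$ is
injective on each of the $d$ regions cut out by the rays of its portrait.
Hence $F_n$ has a univalent inverse branch $h_n:S_n\to S_n$ that prefixes $a$
to angles in $Y$ and $b$ to angles in $Y'$.

Set $Q=abY$ and $Q'=baY'$. By $(*)$, the pairs
\[
\phi_l=(aba^lQ,\ bab^lQ'),\qquad l\ge1,
\]
are disjoint loops at $(Q,Q')$, of lengths $(l+2)qm$. More precisely, any
finitely many of them are loops over a small cube centered at $\Ta^{(n)}$.

If $\xi\in Y$ has a periodic address in the letters $a,b$, then by $(*)$ the
rays $\xi$ and $1-\xi$ land together for every $f_n$. By (P1), for all but
finitely many such $\xi$ both rays land at repelling points of $f_\infty$. By
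(P2), they then land together for $f_\infty$ and are the limits of the closed
rays of $f_n$. Choose four such angles
\[
0<\xi_1<\xi_2<\xi_3<\xi_4<1/D,
\]
of distinct periods, with $Q\cup aQ\subset(\xi_2,\xi_3)$.

For $f_\infty$, the closed strip between the second and third pairs of rays
lies in the open strip between the first and fourth pairs. Hence there are a
domain $\mathcal V$ and a compact set $T\subset\mathcal V$ with the following
properties for all large $n$. We have $\mathcal V\subset S_n$, and $T$
contains $\gamma_n(Q\cup aQ)$ as well as the points of potential $1$ on the
rays $\xi_2$ and $1-\xi_2$. By Koebe's theorems there is a constant $C$,
independent of $n$ and $l$, such that for all $z,z',z''\in T$,
\begin{equation}\label{e:koebe}
|h_n^l(z)-h_n^l(z')|\le C\,|(h_n^l)'(z'')|
\le C^2\,\mathrm{dist}(h_n^l(z),\partial S_n).
\end{equation}

\emph{Step 3: the point $\alpha_\infty$ is parabolic.} We first show that the
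rays $r_0,r_1\in B_2$ land together for $f_\infty$. Let $o_l,o_l',e_l,e_l'$
be the points of potential $D^{-l}$ on the rays $a^l\xi_2$, $b^l(1-\xi_2)$,
$r_0$, $r_1$. By \eqref{e:koebe} we have $|o_l-o_l'|\le C^2|o_l-e_l|$ for
$f_n$, and therefore for $f_\infty$. In the basin of infinity of $f_\infty$,
the points $o_l,e_l$ are a bounded hyperbolic distance apart and tend to the
boundary. So $|o_l-e_l|\to0$, and likewise $|o_l'-e_l'|\to0$. Thus
$|e_l-e_l'|\to0$, as required.

Suppose that $\alpha_\infty$ is repelling. By (P1), (P2) and Step 1, some ray
of $R_2$ lands at $\alpha_\infty$. Since $r_0$ and $r_1$ represent both
cycles in $R_2$, all rays of $R_2$ land there. The rays of $R_1$ then land at
a repelling point of $f_\infty$ too.

Let $S_n'$ be the strip defined as $S_n$ was, but with angles in $B_1$. The
map $F_n$ sends its boundary into the closed rays of $R_1$, and these
converge by (P2). By (P3) the multiplier of $\beta_n$ tends to $1$, so
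$\beta_\infty$ is a multiple fixed point of $f_\infty^{qm}$. It is therefore
not on the limit rays, and $\partial S_n'$ avoids a fixed disk around
$\beta_\infty$ for large $n$. This disk contains $\beta_n$, whose rays lie in
$S_n'$, so the disk lies in $S_n'$. It also contains a second fixed point of
$F_n$, because $\beta_n$ is simple. But $\si^{qm}$ has no fixed angle
interior to $Y\cup Y'$, so $S_n'$ misses all closed fixed rays of $F_n$. This
contradicts (P4).

Hence the multipliers $\lambda_n=(f_n^m)'(\alpha_n)$ satisfy
$|\lambda_n|\to1$. By (P3), $\lambda_n\to e^{2\pi i/q}$.

\emph{Step 4: slow spiraling.} Put $\mu=\lambda_n^q$ and $\e=|\mu-1|$, so
that $\e>0$ and $\e\to0$. All constants below are independent of $n$. The $D$
fixed points of $F_n$ are repelling, so each term in (P5) has real part less
than $\frac12$. Therefore
\[
-\frac D2<\mathrm{Re}\,\frac1{1-\mu}=\frac12-\frac{|\mu|^2-1}{2\e^2},
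\]
which gives $|\mu|=1+O(\e^2)$.

Remove the non-resonant terms of degree at most $2q$ from $f_n^m$ at
$\alpha_n$. The coordinate changes converge as $n\to\infty$, and in the new
coordinate
\[
F_n(z)=\mu z+c_nz^{q+1}+O(z^{2q+1}),\qquad c_n=O(1).
\]
Thus $F_n(z)^{-q}=\mu^{-q}z^{-q}+c_n'+O(|z|^q)$, with $c_n'=O(1)$. The
function $u(z)=z^{-q}-c_n'/(1-\mu^{-q})$ satisfies
\[
u(F_n(z))=\mu^{-q}u(z)+O(|z|^q).
\]
Let $\Delta=\{|z|^q\le c\e\}$, with $c>0$ small and fixed. On
$\Delta\setminus\{0\}$ we obtain
\[
|u(z)|\asymp|z|^{-q},\qquad
\left|\frac{u(F_n(z))}{u(z)}\right|=1+O(\e^2),\qquad
|F_n(z)-z|\asymp\e|z|.
\]

Take $\xi\in Q$ and set $z_l=\gamma_n(a^l\xi)=h_n^l(z_0)$. This backward
orbit starts outside $\Delta$ and converges to $\alpha_n$. When it enters
$\Delta$ for the last time, $|z_l|^q\asymp\e$. By the first two estimates,
this remains true for the next $L=\lfloor\e^{-2}\rfloor$ steps. So there are
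$L$ indices $l$ with $|z_l-z_{l+1}|\asymp\e^{1+1/q}$.

Since $z_0,z_1\in T$, inequality \eqref{e:koebe} bounds $|(h_n^l)'|$ from
below on $T$ by a constant times $\e^{1+1/q}$ for these $l$. Also $F_n'$ is
bounded on the Julia set. Consequently
\[
|(F_n^{l+2})'|<C_1\e^{-1-1/q}\quad\text{on }\gamma_n(aba^lQ).
\]

Concatenate these $L$ loops $\phi_l$ in all possible orders. This gives a
horseshoe with $K=L!$ loops of equal length, for which we can take
$M=(C_1\e^{-1-1/q})^L$. As $n\to\infty$, the ratio $\log K/\log M$ tends to
$2q/(q+1)>\delta$.
\end{proof}

\section{The proof of full dimension in the space of polynomials}

Let $\Pc_d(\nn)$ be the set of polynomials whose Julia set is a dendrite
containing points of valences $n_1,\dots,n_k$ with infinite, pairwise
disjoint orbits that avoid the critical points.

\begin{lem}\label{l:transfer}
Let $\nn$ be maximal, let $\Ta$ be typical, and let $f_*\in\imp(\Ta)$.
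Suppose that a cube centered at $\Ta$ carries a horseshoe with $K$ loops of
length $p$, and that $|(f_*^p)'|<M$ on $\gamma_{f_*}(\Lambda)$, where $M>1$.
Then for every neighborhood $\Nc$ of $f_*$,
\[
\dim_H\bigl(\Pc_d(\nn)\cap\Nc\bigr)\ge(k+1)\frac{\log K}{\log M}.
\]
\end{lem}

\begin{proof}
For a loop $\phi$, let $T_\phi$ be the $\gamma_{f_*}$-image of the part of
$\Lambda$ in the first arc of $\phi$. These compact sets are disjoint.
Indeed, a common point would receive rays with different itineraries. It
would then be precritical, and so have a dense orbit. But this orbit stays in
the compact set $\bigcup_{t<p}f_*^t(\gamma_{f_*}(\Lambda))$, which consists
of cutpoints and hence is not the whole dendrite.

Choose $\eta>0$ and shrink $\Nc$ to a bounded open neighborhood of $f_*$ so
that the $T_\phi$ are $3\eta$ apart, and $|(f^p)'|<M$ within distance $\eta$
of them for all $f\in\Nc$. By Lemma~\ref{l:real} we can shrink $\Nc$ again
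and choose $s_0$ with the following property. If $f\in\Nc$ has connected and
locally connected Julia set, and $x$ lies in the first arc of a concatenation
of $s_0$ loops beginning with $\phi$, then $\gamma_f(x)$ is within $\eta$ of
$T_\phi$. Since $\Ta$ is typical, we can shrink the cube so that all its
impressions meet $\Nc$.

Apply Lemma~\ref{l:frame}, and take the derived horseshoe with parameters $s$
and $s_0$. It has $K^s$ loops, say of length $p'$. For $f$ as above and $x$
in the first arc of a derived loop,
\begin{equation}\label{e:der}
|(f^{p'})'(\gamma_f(x))|\le M_1:=CM^s,
\end{equation}
where $C\ge1$ does not depend on $s$.

Run the construction of Section 4, and choose
$f_\omega\in\imp(\Ta_\omega)\cap\Nc$. By Lemmas~\ref{l:real} and
\ref{l:wander}, almost every $f_\omega$ lies in $\Pc_d(\nn)$ and has $d-1$
distinct critical points. Simple critical points are locally holomorphic
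functions of the polynomial. So, by a countable decomposition, there is a set
$\Omega'$ of such $\omega$, of positive outer measure, on which each critical
value $\gamma_{f_\omega}(v_j(\omega))$ is a Lipschitz function of $f_\omega$.

Let $\omega,\omega'\in\Omega'$ first differ in round $N+1$, and take $j$ and
$\rho$ from Lemma~\ref{l:sep}. Let $\e$ be the distance between $f_\omega$
and $f_{\omega'}$. Let $e_t$ be the distance between the $t$-th iterates of
their $j$-th critical values, so that $e_0=O(\e)$. By Lemma~\ref{l:sep}(1)
and the choice of $s_0$, we have $e_t\ge\eta$ for some
$t\in[\rho,\rho+p']$.

By \eqref{e:der}, there are constants $C_1\ge1$ and $\eta_1\in(0,\eta)$ with
the following property. Each of the $N$ time intervals of
Lemma~\ref{l:sep}(2) multiplies $e_t+C_1\e$ by at most $2M_1$, provided that
this quantity is at most $\eta_1$ at the start of the interval. Each of the
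other $o(N)$ steps up to time $\rho+p'$ multiplies it by at most a constant.
Since it exceeds $\eta_1$ by that time,
\[
\e\,(2M_1)^N\exp(o(N))\ge\eta_1.
\]
Hence $\e\ge c(3M_1)^{-N}$ for some $c>0$. By \eqref{e:mass},
\[
\dim_H\bigl(\Pc_d(\nn)\cap\Nc\bigr)\ge(k+1)\frac{s\log K}{\log(3CM^s)}.
\]
Let $s\to\infty$.
\end{proof}

\begin{thm}\label{t:main}
Let $d\ge3$, let $\nn$ be admissible, and let $\Nc$ be an open set of
polynomials that meets $\Xc_d$. Then
\[
\dim_H\bigl(\Pc_d(\nn)\cap\Nc\bigr)\ge2\Bigl(d-1-\sum_{i=1}^k(n_i-3)\Bigr).
\]
In particular, the polynomials in $\Nc$ whose Julia set is a dendrite with
$d-2$ disjoint orbits of wandering triple points form a set of full Hausdorff
dimension $2d-2$.
\end{thm}

\begin{proof}
We may assume that $\nn$ is maximal, so that the right-hand side equals
$2(k+1)$. By \eqref{e:shilov} there is a cube all of whose impressions lie in
$\Nc$. Lemmas~\ref{l:two} and \ref{l:transfer} give the lower bound
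$(k+1)\delta$ for every $\delta<2$.
\end{proof}

\end{document}
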